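\documentclass[a4paper,10pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\ve}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bnu}{\boldsymbol\nu}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bU}{\mathbf U}
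\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\tS}{\widetilde{\mathbf S}}
\newcommand{\tp}{\widetilde\pi}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Global smoothness for the Ladyzhenskaya--Lions model]
{Global smoothness for the three-dimensional Ladyzhenskaya--Lions model
with no-slip boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider the modified Navier--Stokes equations of Ladyzhenskaya
  and Lions, in which the viscosity grows like $|\nabla\bu|^{p-2}$, in
  a bounded three-dimensional domain with the no-slip condition. For
  $\frac{11}5\le p\le\frac73$ and data of arbitrary size we show that
  the gradient of every weak solution is H\"older continuous up to the
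  boundary for all positive times. If the stress law is smooth, then
  so is the solution.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the global classical solvability of the problem
\begin{equation}\label{eq:main}
  \begin{aligned}
    \partial_t\bu+(\bu\cdot\nabla)\bu-\diver\cS(\nabla\bu)+\nabla\pi&=\bff
    \quad&&\text{in }(0,\infty)\times\Omega,\\
    \diver\bu&=0&&\text{in }(0,\infty)\times\Omega,\\
    \bu&=\mathbf 0&&\text{on }(0,\infty)\times\partial\Omega,\\
    \bu(0)&=\bu_0&&\text{in }\Omega,
  \end{aligned}
\end{equation}
for the velocity $\bu$ and the pressure $\pi$ of a fluid which fills a
bounded domain $\Omega\subset\R^3$ of class $C^\infty$. The force
$\bff$ and the initial velocity $\bu_0$ are not assumed to be small.
The stress law we have in mind is
\begin{equation}\label{eq:example}
  \cS(\nabla\bu)=\Big(\mu_0+\mu_1\big(\delta^2+|\nabla\bu|^2\big)^{\frac{p-2}2}\Big)\nabla\bu,
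\end{equation}
where $p>2$, $\mu_1>0$, $\mu_0,\delta\ge0$ and $\mu_0+\delta>0$. The
system goes back to Ladyzhenskaya~\cite{Lad} and
Lions~\cite[Ch.~2, \S5]{Lions}. It was proposed as a replacement for
the Navier--Stokes equations which is well posed in the large. Weak
solutions exist for $p\ge\frac{11}5$ and are unique for $p\ge\frac52$.
Whether they are smooth has remained open. We know of no exponent $p$
for which it has been shown that $\nabla\bu$ stays bounded for all
smooth data.

We answer this question for $\frac{11}5\le p\le\frac73$. For $t>0$ the
gradient of every weak solution is H\"older continuous up to the
boundary, and if $\delta>0$ the solution is of class $C^\infty$; see
Theorem~\ref{thm:unsteady}. The main step is a global H\"older
estimate for the stress in the steady problem,
Theorem~\ref{thm:steady}.

Most earlier work on regularity is written for the frame indifferent
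model, in which the stress depends on the symmetric part of
$\nabla\bu$. In three dimensions it provides strong solutions, for
$p\ge\frac{11}5$ in the periodic case~\cite{MNRR} and for larger $p$
with the no-slip condition~\cite{MNR,BKR}. It also provides regularity
in time for $p\ge\frac{11}5$~\cite{BKP} and partial
regularity~\cite{Ser}. Solutions with continuous gradient are known
for small data~\cite{Amann}, for short times~\cite{BP}, and in two
dimensions~\cite{KMS,Kap}. For the steady system with the full
gradient, Crispo and Maremonti~\cite{CrM} obtained H\"older continuous
gradients in the whole space, for $p<2$ close to $2$. Much more is
known when there is no pressure. We mention the classical
papers~\cite{Uhl,DBF} on the $p$-Laplace system and the recent results
in~\cite{GWZ} on nonzero boundary values and in~\cite{ISSV} on the
symmetric gradient.

With a pressure, $|\nabla\bu|$ is no longer a subsolution of a scalar
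equation, as it is in~\cite{Uhl,DBF}. Nor can one divide the system by
the viscosity, as in~\cite{GWZ,ISSV}, because $\nabla\pi$ would cease
to be a gradient. Moreover, $p$ cannot be taken as close to $2$ as one
likes, since the convective term requires $p\ge\frac{11}5$. We take
the stress $\bS=\cS(\nabla\bu)$ and the pressure as unknowns. They
solve a first order system with constant coefficients, up to an error
which is pointwise a fixed fraction of $|\nabla\bS|$. We then prove an
inequality for this system in the half-space, with the weight
$|x|^{-1}$ and with constants small enough to absorb the error. The
delicate term is the harmonic part of the pressure, which the wall
generates. Finally, we show that $\partial_t\bu$ is bounded in
$L^q(\Omega)$ for some $q>3$, so that the steady estimate applies at
each time.

Several tools are borrowed. The stress is the main unknown in the work
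of Cianchi and Maz'ya~\cite{CiM}, and Guarnotta and Mosconi~\cite{GM}
bound its curl by a fraction of its gradient for scalar equations.
Power weights with explicit constants were used by Cordes~\cite{Cor}
and Koshelev~\cite{Kos}, and in a half-space in~\cite{GWZ}; for the
weight $|x|^{-1}$ in a fourth order problem see~\cite{MM}. We also use
the Mellin transform as in~\cite{Kon} and Widman's hole
filling~\cite{Wid}. The reduction of a parabolic problem to a steady
one through higher integrability of $\partial_t\bu$ is due to Ne\v cas
and \v Sver\'ak~\cite{NS}. Frehse and Schwarzacher~\cite{FS} used
averaged differences of $\partial_t\bu$ to obtain fractional
derivatives in the mean square sense. We need, and prove, a bound at
every time.

\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec:prelim} contains
the assumptions, the two theorems and the known results on which we
rely. The steady estimate is proved in Section~\ref{sec:steady}, with
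the weighted inequality in Section~\ref{sec:weighted}. The evolution
problem is treated in Section~\ref{sec:unsteady}.

\section{Preliminaries and main results}\label{sec:prelim}

\subsection{Function spaces}
The letter $c$ stands for positive constants whose value may vary. We
write $\|\cdot\|_q$ and $\|\cdot\|_{k,q}$ for the norms of
$L^q(\Omega)$ and $W^{k,q}(\Omega)$. The closures of the solenoidal
fields of class $C_0^\infty(\Omega)$ in $L^2(\Omega)$ and in
$W^{1,q}(\Omega)$ are $L^2_{\diver}$ and $V_q$. Pressures on $\Omega$
have mean value zero.

Latin indices run from $1$ to $3$ and are summed when repeated, and
$\alpha$ takes the values $1,2$. A dot denotes the Euclidean scalar
product of vectors or tensors. We put
$(\nabla\bu)_{ij}=\partial_ju_i$. The operators $\diver$ and $\curl$
act on the rows of a matrix field. Thus
$(\diver\bT)_i=\partial_jT_{ij}$ and
$(\diver\bT^\top)_j=\partial_iT_{ij}$.

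For $m>5$ we set
\[
  X_m(T):=W^{1,m}(0,T;L^m(\Omega))\cap L^m(0,T;W^{2,m}(\Omega)\cap V_m).
\]
Its trace space is $Y_m:=W^{2-2/m,m}(\Omega)\cap V_m$. We have
$X_m(T)\hookrightarrow C([0,T];Y_m)$ and
$Y_m\hookrightarrow C^{1,1-5/m}(\overline\Omega)$.

\subsection{The stress law}
Throughout, $\cS(\bP)=\mu(|\bP|)\bP$ for $\bP\in\R^{3\times3}$.

\begin{definition}
  A positive function $\mu\in C([0,\infty))\cap C^1((0,\infty))$ is
  \emph{admissible} if $\ve(s):=s\mu'(s)/\mu(s)$ tends to $\ve(0):=0$
  as $s\to0$ and
  \begin{equation}\label{eq:index}
    0\le\ve(s)\le\tfrac13\qquad\text{for all }s>0.
  \end{equation}
  It has \emph{$p$-growth} if there are $\kappa_0,\kappa_1>0$ with
  \begin{equation}\label{eq:growth}
    \kappa_0(1+s)^{p-2}\le\mu(s)\le\kappa_1(1+s)^{p-2}
    \qquad\text{for all }s\ge0.
  \end{equation}
\end{definition}

The viscosity in~\eqref{eq:example} has both properties if
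$2<p\le\frac73$. For admissible $\mu$ the map $\cS$ is of class $C^1$,
and
\begin{equation}\label{eq:DS}
  D\cS(\bP)\bQ=\mu(|\bP|)\big(\bQ+\ve(|\bP|)(\bE\cdot\bQ)\bE\big),
  \qquad\bE:=\bP/|\bP|,
\end{equation}
where the second term is absent if $\bP=\mathbf 0$. In particular,
\eqref{eq:growth} gives
\begin{equation}\label{eq:monotone}
  (\cS(\bP)-\cS(\bQ))\cdot(\bP-\bQ)\ge\kappa_0|\bP-\bQ|^2 .
\end{equation}
In the next lemma it matters that the constant is less than $\frac23$.

\begin{lemma}\label{lem:path}
  Let $\mu$ be admissible and
  $\bP\in W^{1,2}(t-\rho,t;\R^{3\times3})$. Then
  \[
    \int_{t-\rho}^t\big(\cS(\bP(t))-\cS(\bP(s))\big)\cdot\bP'(s)\,ds
    \le\frac{119}{192}\,\rho\int_{t-\rho}^t\cS(\bP)'\cdot\bP'\,ds .
  \]
\end{lemma}

\begin{proof}
  Let $\cF(\bP):=\mu(|\bP|)^{1/2}\bP$. We first show that for any two
  matrices
  \begin{equation}\label{eq:secant}
    \mu(|\bP|)^{1/2}|\bP-\bQ|\le\tfrac{17}{16}|\cF(\bP)-\cF(\bQ)| .
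  \end{equation}
  With $\gamma^2=\mu(|\bQ|)/\mu(|\bP|)$, $\gamma>0$, this reads
  $|\bP-\bQ|\le\frac{17}{16}|\bP-\gamma\bQ|$. If $|\bQ|\ge|\bP|$, then
  $\gamma\ge1$ and $|\bP-\gamma\bQ|\ge|\bP-\bQ|$. The case
  $\bQ=\mathbf 0$ is trivial. If $|\bQ|=\theta|\bP|$ with $0<\theta<1$,
  then $\theta^{1/6}\le\gamma\le1$ by~\eqref{eq:index}. The quotient
  $|\bP-\bQ|/|\bP-\gamma\bQ|$ is a monotone function of the cosine of
  the angle between $\bP$ and $\bQ$. Its extreme values are
  $\frac{1-\theta}{1-\gamma\theta}\le1$ and
  \[
    \frac{1+\theta}{1+\gamma\theta}\le1+\theta(1-\theta^{1/6})
    \le1+\frac\theta6\log\frac1\theta\le1+\frac1{6e}<\frac{17}{16}.
  \]
  This proves~\eqref{eq:secant}.

  Now put $d:=(\cS(\bP)'\cdot\bP')^{1/2}$. The maps $D\cS$ and $D\cF$
  have the same eigenspaces, with eigenvalues $\mu$, $(1+\ve)\mu$ and
  $\mu^{1/2}$, $(1+\frac\ve2)\mu^{1/2}$. Hence
  $|\cS(\bP)'|^2\le\frac43\mu(|\bP|)d^2$ and
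  $|\cF(\bP)'|^2\le\frac{49}{48}d^2$. We integrate by parts and
  use~\eqref{eq:secant}. The left-hand side of the assertion becomes
  \begin{align*}
    \int_{t-\rho}^t\cS(\bP)'(s)\cdot\big(\bP(s)-\bP(t-\rho)\big)\,ds
    &\le\frac{17}{16}\cdot\frac76\int_{t-\rho}^td(s)\int_{t-\rho}^sd(r)\,dr\,ds\\
    &=\frac{119}{192}\Big(\int_{t-\rho}^td(s)\,ds\Big)^2,
  \end{align*}
  and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Description of the boundary}\label{sec:boundary}
For $x_0\in\partial\Omega$ we use Cartesian coordinates in which
$x_0=0$ and $\Omega$ is given near $x_0$ by $x_3>a(x_1,x_2)$, where
$a(0)=0$ and $\nabla a(0)=0$. We put
\[
  \Psi(y):=(y_1,y_2,y_3+a(y_1,y_2)),\qquad
  G_r:=\{y\in\R^3:\ |y|<r,\ y_3>0\},
\]
and $\bM:=\nabla\Psi$. For all small $r_0\in(0,1)$, and uniformly in
$x_0$, the map $\Psi$ is defined on $G_{2r_0}$ and satisfies
\begin{equation}\label{eq:chart}
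  |\bM(y)-\mathbf I|\le c|y|,\qquad|\nabla\bM|\le c,\qquad
  \Omega\cap B_{r/2}(x_0)\subset\Psi(G_r)\subset\Omega\cap B_{2r}(x_0)
\end{equation}
for $r\le2r_0$. On $\{y_3=0\}$ the vectors $\bM\be_\alpha$ are tangent
to $\partial\Omega$. We set $R(x_0):=r_0$.

For $x_0\in\Omega$ we use the same symbols with $\Psi(y):=x_0+y$,
$G_r:=B_r(0)$ and
$R(x_0):=\min\{r_0,\frac12\dist(x_0,\partial\Omega)\}$.

\subsection{Main results}
The first theorem is an a priori estimate for the steady problem. Its
constants do not depend on the viscosity.

\begin{theorem}\label{thm:steady}
  Let $q>3$. There are $\lambda\in(0,1)$ and $c$, depending only on
  $\Omega$ and $q$, with the following property. Let $\mu$ be
  admissible, let $\bu\in W^{2,q}(\Omega)\cap V_q$ and
  $\pi\in W^{1,q}(\Omega)$, and put $\bS:=\cS(\nabla\bu)$ and
  $\bg:=-\diver\bS+\nabla\pi$. Then
  \begin{align}
    \|\bS\|_{1,2}+\|\pi\|_{1,2}&\le c\,(\|\bg\|_2+\|\bS\|_1),\label{eq:H1}\\
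    \|\bS\|_{C^{0,\lambda}(\overline\Omega)}+\|\pi\|_{C^{0,\lambda}(\overline\Omega)}
    &\le c\,(\|\bg\|_q+\|\bS\|_1).\label{eq:holder}
  \end{align}
\end{theorem}

Let $\mu$ have $p$-growth with $\frac{11}5\le p\le\frac73$. A
\emph{weak solution} of~\eqref{eq:main} is a field which belongs to
$L^\infty(0,T;L^2_{\diver})\cap L^p(0,T;V_p)$ for all $T<\infty$,
satisfies the first equation when tested with smooth, compactly
supported solenoidal fields, and takes the initial value $\bu_0$. Such
a field lies in $L^{5p/3}((0,T)\times\Omega)$, and $\frac{5p}6\ge p'$.
Hence $\partial_t\bu\in L^{p'}(0,T;V_p^*)$ and
$\bu\in C([0,T];L^2_{\diver})$, and all elements of $L^p(0,T;V_p)$ are
test functions. Weak solutions exist for every
$\bu_0\in L^2_{\diver}$ by the monotonicity method of~\cite{Lad,Lions}.

\begin{theorem}\label{thm:unsteady}
  Let $\mu$ be admissible and have $p$-growth with
  $\frac{11}5\le p\le\frac73$. Let
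  $\bff\in C^\infty([0,\infty)\times\overline\Omega)$ and
  $\bu_0\in L^2_{\diver}$, and let $\bu$ be any weak solution
  of~\eqref{eq:main}.
  \begin{enumerate}
  \item[\rm(i)] For all $0<t_0<T<\infty$ the gradient $\nabla\bu$ is
    H\"older continuous on $[t_0,T]\times\overline\Omega$. There is a
    pressure $\pi$ such that~\eqref{eq:main} holds almost everywhere,
    and
    $\partial_t\bu,\nabla^2\bu,\nabla\pi\in L^m((t_0,T)\times\Omega)$
    for all $m<\infty$.
  \item[\rm(ii)] If $\cS$ is of class $C^\infty$, then
    $\bu,\pi\in C^\infty((0,\infty)\times\overline\Omega)$. If in
    addition $\bu_0\in Y_m$ for some $m>5$, then $\bu\in X_m(T)$ for
    all $T<\infty$, so that $\nabla\bu$ is continuous up to $t=0$.
  \item[\rm(iii)] If $\bu_0\in V_p$, then $\bu$ is the only weak
    solution.
  \end{enumerate}
\end{theorem}

\begin{remark}
  The upper bound $\frac73$ comes from the constants in
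  Proposition~\ref{prop:weighted}, and we do not claim that it is
  optimal. Lemma~\ref{lem:pointwise} uses that the stress is a
  multiple of the full gradient. The model with the symmetric gradient
  is not covered by our proof.
\end{remark}

\subsection{Auxiliary results}
We use the maximal regularity theorem of Bothe and
Pr\"uss~\cite[Theorem~4.1]{BP} for the generalized Stokes system, in
the following special case; see also Solonnikov~\cite{Sol}.

\begin{proposition}\label{prop:BP}
  Let $m>5$. Let $\mathcal A=(A_{ijkl})$ be continuous on
  $[0,T]\times\overline\Omega$, with values in the symmetric positive
  definite maps of $\R^{3\times3}$. For
  $\bg\in L^m((0,T)\times\Omega)$ and $\bv_0\in Y_m$ the problem
  \[
    \partial_tv_i-A_{ijkl}\,\partial_j\partial_lv_k+\partial_i\sigma=g_i,
    \qquad\bv(0)=\bv_0,
  \]
  has a unique solution $\bv\in X_m(T)$,
  $\sigma\in L^m(0,T;W^{1,m}(\Omega))$. Its norm is at most
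  $c\,(\|\bg\|_{L^m((0,T)\times\Omega)}+\|\bv_0\|_{Y_m})$.
\end{proposition}

By a Neumann series, $c$ is uniform on compact sets of such
coefficients. The proposition remains true if terms of order zero and
one with coefficients in $L^m((0,T)\times\Omega)$ are added, since
these are small perturbations on short time intervals. The next two
lemmas are standard.

\begin{lemma}\label{lem:local}
  Let $\mu$ be admissible, let $\cS$ and $\bff$ be smooth, and let
  $\bu_0\in Y_m$, $m>5$. Then~\eqref{eq:main} has a solution on a
  maximal interval $[0,T^*)$ with $\bu\in X_m(T)$ for all $T<T^*$, and
  $\bu,\pi\in C^\infty((0,T^*)\times\overline\Omega)$. If
  $T^*<\infty$, then $\nabla\bu$ is not uniformly continuous on
  $[0,T^*)\times\overline\Omega$.
\end{lemma}

\begin{proof}
  Local existence and uniqueness follow as in~\cite{BP} from the
  contraction principle and Proposition~\ref{prop:BP} with
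  $\mathcal A=D\cS(\nabla\bu_0)$. Suppose that $T^*<\infty$ and that
  $\nabla\bu$ is uniformly continuous. Then the proposition applies on
  $[0,T^*]$ with $\mathcal A=D\cS(\nabla\bu)$ and
  $\bg=\bff-(\bu\cdot\nabla)\bu$. It gives $\bu\in X_m(T^*)$. Thus
  $\bu(T^*)\in Y_m$ and the solution can be continued, a contradiction.

  For $T<T^*$ and $\gamma$ near $1$, the pair
  $(\bv,\sigma)(t):=(\bu(\gamma t),\gamma\pi(\gamma t))$ solves
  \[
    \partial_t\bv+\gamma(\bv\cdot\nabla)\bv-\gamma\diver\cS(\nabla\bv)
    +\nabla\sigma-\gamma\bff(\gamma t)=\mathbf 0,\qquad\bv(0)=\bu_0 .
  \]
  The left-hand sides are smooth functions of
  $(\gamma,\bv,\sigma)$ in the spaces of Proposition~\ref{prop:BP}, and
  their derivative in $(\bv,\sigma)$ is an isomorphism. By the implicit
  function theorem $\bv\in X_m(T)$ depends smoothly on $\gamma$. Hence
  $\bu\in C^\infty((0,T^*);Y_m)$. At fixed time, $\bu$ and its time
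  derivatives solve steady systems of Stokes type with leading
  coefficients $D\cS(\nabla\bu)$. Suppose that all $\partial_t^j\bu$
  are bounded in $C^{k,1-5/m}(\overline\Omega)$, locally in time, as is
  the case for $k=1$. Then the Schauder theory of~\cite{ADN}, applied
  successively for $j=0,1,2,\dots$, gives the same for $k+1$. So $\bu$
  is smooth, and by the equation so is $\pi$.
\end{proof}

\begin{lemma}\label{lem:unique}
  Under the assumptions of Theorem~\ref{thm:unsteady}, let $\bu$ and
  $\overline\bu$ be weak solutions with the same data. If
  $\overline\bu\in L^\infty(0,T;V_2)$, then $\bu=\overline\bu$ on
  $[0,T]$.
\end{lemma}

\begin{proof}
  Test the difference of the equations with $\bv=\bu-\overline\bu$.
  By~\eqref{eq:monotone},
  \[
    \tfrac12\tfrac d{dt}\|\bv\|_2^2+\kappa_0\|\nabla\bv\|_2^2
    \le\|\nabla\overline\bu\|_2\|\bv\|_4^2
    \le c\,\|\bv\|_2^{1/2}\|\nabla\bv\|_2^{3/2}.
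  \]
  The inequalities of Young and Gronwall give $\bv=\mathbf 0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:steady}}\label{sec:steady}

For a matrix field $\bT$ we define
\begin{equation}\label{eq:Gamma}
  \Gamma(\nabla\bT):=\Big(\tfrac{57}4|\curl\bT|^2
  +\tfrac{243}{16}|\diver\bT^\top|^2\Big)^{1/2}.
\end{equation}
This is a seminorm of $\nabla\bT$. It vanishes if $\bT$ is the
gradient of a solenoidal field. We show that for the stress it is
pointwise smaller than the full gradient, and that it controls the
full gradient in a weighted norm.

\subsection{The curl of the stress}

\begin{lemma}\label{lem:pointwise}
  Under the assumptions of Theorem~\ref{thm:steady} we have
  \[
    \Gamma(\nabla\bS)\le\theta_0|\nabla\bS|\quad\text{a.e.\ in }\Omega,
    \qquad\theta_0:=\big(\tfrac{471}{472}\big)^{1/2}.
  \]
\end{lemma}

\begin{proof}
  Put $H_{ijk}:=\mu(|\nabla\bu|)\,\partial_j\partial_ku_i$. Then
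  \begin{equation}\label{eq:Hsym}
    H_{ijk}=H_{ikj},\qquad H_{iik}=0 .
  \end{equation}
  At almost every point where $\nabla\bu=\mathbf 0$ we have
  $\partial_kS_{ij}=H_{ijk}$, so that $\Gamma(\nabla\bS)=0$. Elsewhere
  \eqref{eq:DS} gives
  \[
    \partial_kS_{ij}=H_{ijk}+\ve E_{ij}\nu_k,\qquad
    \bE:=\nabla\bu/|\nabla\bu|,\qquad\nu_k:=E_{ij}H_{ijk},
  \]
  with $\ve=\ve(|\nabla\bu|)$. We fix the point and rotate the
  coordinates so that $\bnu=|\bnu|\be_3$. Let
  \[
    \xi:=\sum_{i,\alpha}E_{i\alpha}^2\le1,\qquad
    \eta:=\sum_jE_{3j}^2\le1 .
  \]
  By~\eqref{eq:Hsym},
  \begin{equation}\label{eq:three}
    \begin{gathered}
      |\curl\bS|^2=\ve^2\xi|\bnu|^2,\qquad
      |\diver\bS^\top|^2=\ve^2\eta|\bnu|^2,\\
      |\nabla\bS|^2=|\bH|^2+(2\ve+\ve^2)|\bnu|^2 .
    \end{gathered}
  \end{equation}
  Since $\bE$ is trace free, $E_{33}^2\le2(E_{11}^2+E_{22}^2)$. Hence
  \begin{equation}\label{eq:xieta}
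    1+\xi=2\xi+\sum_iE_{i3}^2\ge2\sum_\alpha E_{3\alpha}^2
    +2(E_{11}^2+E_{22}^2)+E_{33}^2\ge2\eta .
  \end{equation}

  Again by~\eqref{eq:Hsym}, we have $|\bnu|=\bH\cdot\bU$ for
  \[
    U_{ijk}:=\tfrac12(E_{ij}\delta_{k3}+E_{ik}\delta_{j3})
    -\tfrac18(\delta_{ij}E_{3k}+\delta_{ik}E_{3j}).
  \]
  Expanding the square gives
  $|\bU|^2=(1-\frac\xi2)-\frac\eta4+\frac\eta8=1-s$, where
  $s:=\frac\xi2+\frac\eta8$. Thus $|\bnu|^2\le(1-s)|\bH|^2$. Since
  $4s(1-s)\le1$, it follows that $|\bH|^2\ge4s|\bnu|^2$. For
  $0\le\ve\le\frac13$ we have $1\ge9\ve^2$ and
  $2\ve+\ve^2\ge7\ve^2$. Therefore
  \[
    |\nabla\bS|^2\ge\ve^2|\bnu|^2N,\qquad
    N:=18\xi+\tfrac92\eta+7\le\tfrac{59}2 .
  \]
  On the other hand, \eqref{eq:xieta} and $\xi\le1$ yield
  \[
    N-\tfrac{57}4\xi-\tfrac{243}{16}\eta
    =7+\tfrac{15}4\xi-\tfrac{171}{16}\eta
    \ge\tfrac{53}{32}-\tfrac{51}{32}\xi\ge\tfrac1{16}\ge\tfrac N{472}.
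  \]
  With~\eqref{eq:three} we obtain
  $\Gamma(\nabla\bS)^2\le\frac{471}{472}\ve^2|\bnu|^2N
  \le\theta_0^2|\nabla\bS|^2$.
\end{proof}

\subsection{A weighted inequality in the half-space and in the whole
space}\label{sec:weighted}
In this section $G$ is either $\R^3_+=\{x_3>0\}$ or $\R^3$, and
\[
  \|v\|_*^2:=\int_G|v|^2\,\frac{dx}{|x|}.
\]
If $G=\R^3_+$ we impose on matrix fields the boundary condition
\begin{equation}\label{eq:bc}
  T_{i\alpha}=0\quad\text{and}\quad T_{33}=0\qquad\text{on }\{x_3=0\}.
\end{equation}
No boundary condition is imposed on the pressure.

\begin{proposition}\label{prop:weighted}
  Let $q>3$. Let the matrix field $\bT$ and the function $\sigma$
  belong to $W^{1,q}(G)$ and have bounded support. If $G=\R^3_+$,
  assume~\eqref{eq:bc}. Then, with an absolute constant $c_0$,
  \[
    \|\nabla\bT\|_*\le\|\Gamma(\nabla\bT)\|_*
    +c_0\|\diver\bT-\nabla\sigma\|_* .
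  \]
\end{proposition}

We first treat homogeneous fields, which may be complex valued. Fix
$\tau\in\R\setminus\{0\}$ and let $\Sigma$ be the intersection of $G$
with the unit sphere. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the
scalar product and the norm of $L^2(\Sigma)$, the former being
antilinear in the second entry. A function \emph{has degree}
$z\in\mathbb C$ if it is of the form $|x|^zv(x/|x|)$ with
$v\in W^{1,2}(\Sigma)$. The symbol $\nabla$ still denotes the gradient
in $\R^3$, while $\nabla_\Sigma$ and $\Delta_\Sigma$ act on the sphere.

If $v$ has degree $\ii\tau$ and $\phi$ has degree $\ii\tau-2$, then
$v\overline\phi$ is homogeneous of degree $-2$. The divergence theorem
on $G\cap\{1<|x|<2\}$ gives
\begin{equation}\label{eq:parts}
  (\partial_jv,\phi)+(v,\partial_j\phi)
  =-\delta_{j3}\int_{\partial\Sigma}v\overline\phi .
\end{equation}
If $v$ has degree $\ii\tau$ and $\chi$ has degree $\ii\tau-1$, then
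\begin{equation}\label{eq:polar}
  \begin{gathered}
    (\nabla v,\nabla\chi)=(\nabla_\Sigma v,\nabla_\Sigma\chi)
    +(\tau^2-\ii\tau)(v,\chi),\\
    \|\nabla v\|^2=\|\nabla_\Sigma v\|^2+\tau^2\|v\|^2,\qquad
    \|\nabla\chi\|^2=\|\nabla_\Sigma\chi\|^2+(1+\tau^2)\|\chi\|^2 .
  \end{gathered}
\end{equation}
The first positive eigenvalue of $-\Delta_\Sigma$ on the sphere is
$2$. By even or odd reflection,
\begin{equation}\label{eq:poincare}
  \|\nabla_\Sigma v\|^2\ge2\|v\|^2
\end{equation}
if $v$ has mean value zero on $\Sigma$, or if $\Sigma$ is the
hemisphere and $v=0$ on $\partial\Sigma$.

\begin{lemma}\label{lem:dual}
  Let $v\ne0$ have degree $\ii\tau$ and put
  $L:=\|\nabla_\Sigma v\|^2/\|v\|^2$. Assume that $L\ge2$ or
  $2L\le\tau^2+\tau^4$. Then there is a constant multiple $v^*$ of
  $v/|x|$ such that $(\nabla v,\nabla v^*)$ is real and
  \[
    \|\nabla v^*\|=\|\nabla v\|,\qquad
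    (\nabla v,\nabla v^*)\ge\sqrt{2/3}\,\|\nabla v\|^2 .
  \]
\end{lemma}

\begin{proof}
  Let $\|v\|=1$, $N:=L+\tau^2$ and $\chi:=v/|x|$. By~\eqref{eq:polar},
  $\|\nabla v\|^2=N$, $\|\nabla\chi\|^2=N+1$ and
  $(\nabla v,\nabla\chi)=N-\ii\tau$. The claim follows because
  \[
    3(N^2+\tau^2)-2N(N+1)=N^2+\tau^2-2L\ge0
  \]
  under either assumption.
\end{proof}

For $v=0$ we put $v^*:=0$. The next lemma is the central estimate.

\begin{lemma}\label{lem:pressure}
  Let $\bT$ and $\sigma$ have degree $\ii\tau$, and
  assume~\eqref{eq:bc} if $G=\R^3_+$. Put
  $\bg:=\diver\bT-\nabla\sigma$, $K:=\|\curl\bT\|$ and
  $B:=\|\diver\bT^\top\|+3\|\bg\|$. Then
  \[
    \|\nabla\sigma\|^2\le\tfrac{15}2K^2+\tfrac{81}8B^2 .
  \]
\end{lemma}

\begin{proof}
  Let $\mathcal D$ be the space of functions of degree $\ii\tau-1$
  which vanish on $\partial\Sigma$; for $G=\R^3$ this is no condition.
  Let $\bb:=\diver\bT^\top-\bg$. For smooth $\chi\in\mathcal D$
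  vanishing near $\partial\Sigma$, \eqref{eq:parts} gives
  $(\diver(\bT-\bT^\top),\nabla\chi)=-(\bT-\bT^\top,\nabla^2\chi)=0$.
  By density,
  \begin{equation}\label{eq:poisson}
    (\nabla\sigma,\nabla\chi)=(\bb,\nabla\chi)
    \qquad\text{for all }\chi\in\mathcal D .
  \end{equation}
  If $G=\R^3$, write $\sigma=\sigma_1+\sigma_2$, where on $\Sigma$ the
  first term is constant and the second has mean value zero. They are
  orthogonal for all the forms in~\eqref{eq:polar}, and
  Lemma~\ref{lem:dual} applies to both. The choice
  $\chi=\sigma_1^*+\sigma_2^*$ gives
  $\|\nabla\sigma\|^2\le\frac32B^2$. From now on $G=\R^3_+$.

  \emph{Step 1: Splitting of the pressure.} The real part of the first
  form in~\eqref{eq:polar} is coercive on $W^{1,2}_0(\Sigma)$. By the
  Lax--Milgram lemma we can write $\sigma=\sigma_D+h$, where both terms
  have degree $\ii\tau$, $\sigma_D=0$ on $\partial\Sigma$, and
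  \begin{equation}\label{eq:harmonic}
    (\nabla h,\nabla\chi)=0\qquad\text{for all }\chi\in\mathcal D .
  \end{equation}
  Thus $h$ is harmonic. By~\eqref{eq:poincare}, Lemma~\ref{lem:dual}
  applies to $\sigma_D$, and~\eqref{eq:poisson} with $\chi=\sigma_D^*$
  gives
  \begin{equation}\label{eq:sigmaD}
    \|\nabla\sigma_D\|^2\le\tfrac32B^2 .
  \end{equation}
  The choice $\chi=\sigma_D/|x|$ in~\eqref{eq:harmonic} shows that
  $(\nabla h,\nabla\sigma_D)=\ii\tau(h,\sigma_D)$. By~\eqref{eq:polar}
  and~\eqref{eq:poincare}, the modulus of this number is at most
  $2^{-1/2}\|\nabla h\|\|\nabla\sigma_D\|$. Young's inequality now gives
  \begin{equation}\label{eq:sum}
    \|\nabla\sigma\|^2\le\tfrac54\|\nabla h\|^2+3\|\nabla\sigma_D\|^2 .
  \end{equation}

  \emph{Step 2: Harmonic test functions.} Let $\psi$ be harmonic in
  $\R^3_+$, of degree $\ii\tau-1$ and smooth on $\overline\Sigma$. We
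  claim that
  \begin{equation}\label{eq:claim}
    |(\nabla h,\nabla\psi)|\le(4K^2+3B^2)^{1/2}\|\nabla\psi\| .
  \end{equation}
  Put $\phi:=\partial_3\psi$. The field
  $\nabla\psi+\nabla(x_3\phi)-2\phi\,\be_3$ is solenoidal, and its
  third component vanishes on $\{x_3=0\}$. By~\eqref{eq:parts} it is
  orthogonal to $\nabla\sigma$. Also $(\nabla\sigma_D,\nabla\psi)=0$
  by~\eqref{eq:parts}, and $x_3\phi\in\mathcal D$. Hence
  \eqref{eq:poisson} yields
  \[
    (\nabla h,\nabla\psi)=(\nabla\sigma,\nabla\psi)
    =2(\partial_3\sigma,\phi)-(\bb,\nabla(x_3\phi)).
  \]
  Let $\bz$ be the third row of $\bT$, so that
  $\partial_3\sigma=\diver\bz-g_3$. By~\eqref{eq:bc} all three
  components of $\bz$ vanish on $\partial\Sigma$. Therefore
  $(\nabla z_3,\nabla\psi)=0$ and
  \[
    (\diver\bz,\phi)=-(\bz,\partial_3\nabla\psi)
    =(\partial_3\bz-\nabla z_3,\nabla\psi).
  \]
  The third component of $\partial_3\bz-\nabla z_3$ is zero. Up to
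  sign and order, the other two are components of $\curl\bz$. With
  $\nabla'=(\partial_1,\partial_2)$ we conclude that
  \begin{equation}\label{eq:almost}
    |(\nabla h,\nabla\psi)|\le2K\|\nabla'\psi\|+2\|\bg\|\|\phi\|
    +\|\bb\|\|\nabla(x_3\phi)\| .
  \end{equation}

  Since $\phi$ is harmonic,
  $|\nabla(x_3\phi)|^2=|\phi|^2+x_3\partial_3|\phi|^2
  +\frac12x_3^2\Delta|\phi|^2$. We multiply by $|x|$, which makes each
  term homogeneous of degree $-3$, and integrate by parts as
  in~\eqref{eq:parts}. There are no boundary terms. On $\Sigma$ we have
  $\partial_3(x_3|x|)=1+x_3^2$ and $\Delta(x_3^2|x|)=2+6x_3^2$. Thus
  \[
    \|\nabla(x_3\phi)\|^2=\int_\Sigma(1+2x_3^2)|\phi|^2\le3\|\phi\|^2 .
  \]
  So the right-hand side of~\eqref{eq:almost} is at most
  $2K\|\nabla'\psi\|+\sqrt3B\|\partial_3\psi\|$, and~\eqref{eq:claim}
  follows.

  \emph{Step 3: Choice of $\psi$.} Let $\vartheta$ and $\varphi$ be the
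  polar and the azimuthal angle. Expand $h=\sum_{n\in\mathbb Z}h_n$
  with $h_n=|x|^{\ii\tau}P_n(\vartheta)e^{\ii n\varphi}$. Different
  modes are orthogonal for all the forms in~\eqref{eq:polar}. Each
  $h_n$ satisfies~\eqref{eq:harmonic}, that is,
  $\Delta_\Sigma h_n=(\tau^2-\ii\tau)h_n$ on $\Sigma$. It is smooth on
  $\overline\Sigma$, because the ordinary differential equation for
  $P_n$ is regular at the equator.

  Lemma~\ref{lem:dual} applies to every $h_n$. For $n\neq0$ this
  follows from~\eqref{eq:poincare}. The function $h_0$ has a constant
  value $\ell_0$ on $\partial\Sigma$. Testing its equation with
  $h_0-\ell_0$ and using~\eqref{eq:poincare}, we get
  \[
    \|\nabla_\Sigma h_0\|^2\le|\tau^2-\ii\tau|\,\|h_0\|\,\|h_0-\ell_0\|
    \le\Big(\frac{\tau^4+\tau^2}2\Big)^{1/2}\|h_0\|\,\|\nabla_\Sigma h_0\| .
  \]
  This is the second alternative in the lemma.

  The function $h_n^*$ is in general not harmonic. However,
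  $|x|^{\ii\tau-1}\overline{P_n(\vartheta)}e^{\ii n\varphi}$ is
  harmonic, because $\tau^2+\ii\tau=-(\ii\tau-1)\ii\tau$. If
  $h_n^*=\gamma_nh_n/|x|$, we let
  $\psi_n:=\gamma_n'|x|^{\ii\tau-1}\overline{P_n}e^{\ii n\varphi}$,
  where $|\gamma_n'|=|\gamma_n|$ and the argument of $\gamma_n'$ is
  chosen so that $\psi_n=h_n^*$ on $\partial\Sigma$.
  By~\eqref{eq:polar} and~\eqref{eq:harmonic},
  \[
    \|\nabla\psi_n\|=\|\nabla h_n^*\|=\|\nabla h_n\|,\qquad
    (\nabla h_n,\nabla\psi_n)=(\nabla h_n,\nabla h_n^*)
    \ge\sqrt{2/3}\,\|\nabla h_n\|^2 .
  \]
  We insert $\psi=\sum_{|n|\le n_0}\psi_n$ in~\eqref{eq:claim} and let
  $n_0\to\infty$. This gives $\|\nabla h\|^2\le6K^2+\frac92B^2$.
  Together with~\eqref{eq:sigmaD} and~\eqref{eq:sum}, it proves the
  lemma.
\end{proof}

\begin{lemma}\label{lem:divcurl}
  Let the vector field $\bv$ have degree $\ii\tau$. If $G=\R^3_+$,
  assume that $v_1=v_2=0$ on $\partial\Sigma$. Then
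  $\|\nabla\bv\|^2\le\frac32\|\diver\bv\|^2+3\|\curl\bv\|^2$.
\end{lemma}

\begin{proof}
  If $G=\R^3_+$, extend $v_1,v_2$ as odd functions of $x_3$ and $v_3$
  as an even one. So we may assume $G=\R^3$. We expand $\bv$ in vector
  spherical harmonics. Terms which belong to different elements $Y$ of
  an orthonormal basis of spherical harmonics are orthogonal for the
  three quadratic forms. Hence it suffices to consider
  \[
    \bv=z_1Yx+z_2\nabla_\Sigma Y+z_3\,x\times\nabla_\Sigma Y
    \quad\text{on }\Sigma,
  \]
  where $z_j\in\mathbb C$, $-\Delta_\Sigma Y=LY$ and $L=l(l+1)$,
  $l\in\mathbb N_0$. For this field
  \begin{align*}
    \|\diver\bv\|^2&=|(2+\ii\tau)z_1-Lz_2|^2,\\
    \|\curl\bv\|^2&=L|(1+\ii\tau)z_2-z_1|^2+L(L+1+\tau^2)|z_3|^2,\\
    \|\nabla\bv\|^2&=(L+2+\tau^2)|z_1|^2-4L\Real(z_1\overline{z_2})
    +L(L+\tau^2)(|z_2|^2+|z_3|^2).
  \end{align*}
  In $\frac32\|\diver\bv\|^2+3\|\curl\bv\|^2-\|\nabla\bv\|^2$ the
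  coefficient of $|z_3|^2$ is nonnegative. The remaining terms are
  \[
    \big(4+2L+\tfrac{\tau^2}2\big)|z_1|^2
    -2L\Real\big((4-\tfrac32\ii\tau)z_1\overline{z_2}\big)
    +L\big(\tfrac L2+3+2\tau^2\big)|z_2|^2 .
  \]
  The determinant of this Hermitian form is
  \[
    L\big((L-2)(L-6)+(2L+\tfrac{19}2)\tau^2+\tau^4\big).
  \]
  It is nonnegative for $L\in\{0,2,6,12,\dots\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weighted}]
  Let first $\bT$ and $\sigma$ be as in Lemma~\ref{lem:pressure}.
  Lemma~\ref{lem:divcurl}, applied to the rows of $\bT$, gives
  $\|\nabla\bT\|^2\le\frac32(\|\nabla\sigma\|+\|\bg\|)^2+3K^2$. Since
  $\frac32\cdot\frac{15}2+3=\frac{57}4$ and
  $\frac32\cdot\frac{81}8=\frac{243}{16}$, Lemma~\ref{lem:pressure} and
  the triangle inequality yield
  \begin{equation}\label{eq:homog}
    \|\nabla\bT\|\le\|\Gamma(\nabla\bT)\|+c_0\|\diver\bT-\nabla\sigma\|,
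  \end{equation}
  where $c_0$ does not depend on $\tau$.

  Now let $\bT$ and $\sigma$ be as in the proposition. Since $q>3$,
  they are bounded and their gradients have finite norm $\|\cdot\|_*$.
  Let $\zeta_j$ be $0$ for $|x|\le j^{-2}$, $1$ for $|x|\ge j^{-1}$,
  and affine in $\log|x|$ in between. Then $\|\nabla\zeta_j\|_*\to0$.
  Multiplying by $\zeta_j$, we may thus assume that $\bT$ and $\sigma$
  vanish near the origin. The Mellin transform
  \[
    \bT_\tau(x):=\frac1{\sqrt{2\pi}}\int_0^\infty\bT(sx)\,s^{-\ii\tau}\,\frac{ds}s
  \]
  has degree $\ii\tau$ and inherits~\eqref{eq:bc}. Define $\sigma_\tau$
  in the same way. For $x\in\Sigma$, $\nabla\bT_\tau(x)$ is the Fourier
  transform of $s(\nabla\bT)(sx)$ in the variable $\log s$. By
  Plancherel's theorem,
  \[
    \int_\R\|\mathcal L(\nabla\bT_\tau,\nabla\sigma_\tau)\|^2\,d\tau
    =\|\mathcal L(\nabla\bT,\nabla\sigma)\|_*^2
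  \]
  for every linear map $\mathcal L$ with constant coefficients. It
  remains to apply~\eqref{eq:homog} to $(\bT_\tau,\sigma_\tau)$ and to
  take the norm in $L^2(d\tau)$.
\end{proof}

\subsection{Regularity in the interior and up to the boundary}

\begin{proof}[Proof of Theorem~\ref{thm:steady}]
  Let $x_0\in\overline\Omega$. With the notation of
  Section~\ref{sec:boundary} and $R:=R(x_0)$, define on $G_{2R}$
  \[
    \tS:=\bM^{-1}(\bS\circ\Psi)\bM,\qquad\tp:=\pi\circ\Psi,\qquad
    \omega:=(|\bg|+|\bS|)\circ\Psi .
  \]
  The field $\tS$ is trace free. If $x_0\in\partial\Omega$, then
  $\tS\be_\alpha=\mathbf 0$ on $\{y_3=0\}$, because the tangential
  derivatives of $\bu$ vanish on $\partial\Omega$. Hence $\tS$
  satisfies~\eqref{eq:bc}. By~\eqref{eq:chart},
  \[
    |\nabla\tS-(\nabla\bS)\circ\Psi|\le c\,r_0|\nabla\tS|+c\,\omega .
  \]
  Lemma~\ref{lem:pointwise} and the equation
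  $\nabla\pi=\diver\bS+\bg$ therefore give
  \begin{equation}\label{eq:flat}
    \begin{gathered}
      \Gamma(\nabla\tS)\le(\theta_0+c\,r_0)|\nabla\tS|+c\,\omega,\qquad
      |\nabla\tp|\le c\,(|\nabla\tS|+\omega),\\
      |\diver\tS-\nabla\tp|\le c\,r_0|\nabla\tS|+c\,\omega .
    \end{gathered}
  \end{equation}
  We fix $r_0$, depending only on $\Omega$, so that
  $\theta_0+(1+c_0)c\,r_0<1$.

  Let $r\le R$ and $A_r:=G_{2r}\setminus\overline{G_r}$. Take
  $\zeta\in C_0^\infty(B_{2r}(0))$ with $0\le\zeta\le1$, $\zeta=1$ on
  $B_r(0)$ and $|\nabla\zeta|\le2/r$. Let $\pi_0\in\R$, and let $\bS_0$
  be a constant matrix, which satisfies~\eqref{eq:bc} if
  $x_0\in\partial\Omega$. We apply Proposition~\ref{prop:weighted} to
  $\zeta(\tS-\bS_0)$ and $\zeta(\tp-\pi_0)$. By~\eqref{eq:flat} and the
  choice of $r_0$, the term $\|\zeta\nabla\tS\|_*$ on the right can be
  absorbed. We obtain
  \begin{equation}\label{eq:cacc}
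    \cE(r):=\int_{G_r}\frac{|\nabla\tS|^2}{|y|}\,dy
    \le\frac c{r^3}\int_{A_r}|\tS-\bS_0|^2+|\tp-\pi_0|^2\,dy
    +c\int_{G_{2r}}\frac{\omega^2}{|y|}\,dy .
  \end{equation}

  To prove~\eqref{eq:H1}, take $\bS_0=\mathbf 0$, $\pi_0=0$ and $r=R$.
  If $x_0\in\partial\Omega$ or $\dist(x_0,\partial\Omega)\ge r_0/8$,
  then $R\ge r_0/16$ and
  \[
    \int_{\Omega\cap B_{R/2}(x_0)}|\nabla\bS|^2\,dx
    \le c\int_\Omega\frac{|\bg|^2+|\bS|^2+|\pi|^2}{|x-x_0|}\,dx .
  \]
  We integrate this inequality in $x_0$, over $\partial\Omega$ with
  respect to surface measure and over the interior set with respect to
  Lebesgue measure, and add the results. Both integrals of
  $|x-x_0|^{-1}$ are bounded uniformly in $x$. On the left, every
  $x\in\Omega$ is covered by a set of centres $x_0$ whose measure is
  bounded from below. Hence
  $\|\nabla\bS\|_2\le c\,(\|\bg\|_2+\|\bS\|_2+\|\pi\|_2)$. By the
  inequality of Ne\v cas,
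  $\|\pi\|_2\le c\|\nabla\pi\|_{W^{-1,2}}\le c\,(\|\bS\|_2+\|\bg\|_2)$.
  Interpolation of $\|\bS\|_2$ between $\|\bS\|_{1,2}$ and $\|\bS\|_1$,
  and the equation for $\nabla\pi$, give~\eqref{eq:H1}.

  To prove~\eqref{eq:holder}, put $\Lambda:=\|\bg\|_q+\|\bS\|_q$. By
  H\"older's inequality the last integral in~\eqref{eq:cacc} is at most
  $c\,r^{2-6/q}\Lambda^2$. Let $\pi_0$ and $\bS_0$ be the mean values
  of $\tp$ and $\tS$ over $A_r$. If $x_0\in\partial\Omega$, we replace
  by zero those entries of $\bS_0$ which occur in~\eqref{eq:bc}; the
  corresponding entries of $\tS$ vanish on $\{y_3=0\}$. Poincar\'e's
  inequality and~\eqref{eq:flat} give
  \begin{equation}\label{eq:hole}
    \cE(r)\le\frac cr\int_{A_r}|\nabla\tS|^2\,dy+c\,r^{2-6/q}\Lambda^2 .
  \end{equation}
  The first term on the right is at most $c\,(\cE(2r)-\cE(r))$. Hence
  there is $\theta_1\in(0,1)$ with
  $\cE(r)\le\theta_1\cE(2r)+c\,r^{2-6/q}\Lambda^2$ for $r\le R$. Fix
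  $\lambda\in(0,1-\frac3q)$ with $4^\lambda\theta_1<1$. We iterate, use
  \eqref{eq:hole} to bound $\cE(R)$, and return to the original
  variables. For $r\le R/2$ this yields
  \begin{equation}\label{eq:decay}
    \frac1{r^{1+2\lambda}}\int_{\Omega\cap B_r(x_0)}|\nabla\bS|^2\,dx
    \le\frac c{R^{1+2\lambda}}\int_{\Omega\cap B_{4R}(x_0)}|\nabla\bS|^2\,dx
    +c\,\Lambda^2 .
  \end{equation}

  We claim that the left-hand side is at most $c\Lambda^2$ for all
  $x_0\in\overline\Omega$ and all $r>0$. If $R=r_0$, in particular at
  boundary points, this follows from~\eqref{eq:decay}
  and~\eqref{eq:H1}. Otherwise $\dist(x_0,\partial\Omega)=2R$. For
  $r\ge R/2$ the ball $B_r(x_0)$ then lies in a ball of radius $5r$
  centred on $\partial\Omega$, so the claim holds for these $r$. For
  $r<R/2$ it follows from~\eqref{eq:decay} and the case $r=4R$.

  By the equation the same bound holds for $\nabla\pi$. Morrey's
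  Dirichlet growth theorem now bounds $\bS$ and $\pi$ in
  $C^{0,\lambda}(\overline\Omega)$ by $c\Lambda$. Interpolation of
  $\|\bS\|_q$ between $\|\bS\|_{C^{0,\lambda}}$ and $\|\bS\|_1$
  gives~\eqref{eq:holder}.
\end{proof}

\section{Proof of Theorem~\ref{thm:unsteady}}\label{sec:unsteady}

In this section $\mu$ and $\bff$ are as in Theorem~\ref{thm:unsteady}.
The theorem will follow from an a priori estimate.

\begin{proposition}\label{prop:apriori}
  Let $0<t_0<T<\infty$ and $m>5$. Let $(\bu,\pi)$
  solve~\eqref{eq:main} on $(0,T)$, with $\bu\in X_m(T')$ for all
  $T'<T$. Then
  \begin{gather}
    \sup_{0<t<T}\|\nabla\bu(t)\|_p+\int_0^T\|\partial_t\bu\|_2^2\,dt\le c,
    \label{eq:strong}\\
    \|\nabla\bu\|_{C^{0,\beta}([t_0,T)\times\overline\Omega)}\le c .
    \label{eq:final}
  \end{gather}
  Here $\beta>0$ depends only on $\Omega$. The constants $c$ depend
  only on $\Omega$, $p$, $\kappa_0$, $\kappa_1$, $\bff$, $T$, an upper
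  bound for $\|\nabla\bu_0\|_p$ and, in~\eqref{eq:final}, on $t_0$.
\end{proposition}

We write $\bS:=\cS(\nabla\bu)$ and $\bw:=\partial_t\bu$. For almost
every $t$, Theorem~\ref{thm:steady} applies with $q=\frac{16}5$ and
\begin{equation}\label{eq:rhs}
  \bg=\bff-\bw-(\bu\cdot\nabla)\bu .
\end{equation}

\subsection{Estimates of the convective term}
Let
\[
  y(t):=1+\int_\Omega\int_0^{|\nabla\bu(t)|}\mu(s)s\,ds\,dx .
\]
This quantity is comparable to $1+\|\nabla\bu(t)\|_p^p$. Testing the
equation with $\bu$ gives $\int_0^Ty\,dt\le c$. Testing with $\bw$
gives
\begin{equation}\label{eq:testw}
  \tfrac12\|\bw\|_2^2+y'\le\|\bff\|_2^2+\|(\bu\cdot\nabla)\bu\|_2^2 .
\end{equation}
Since $p\ge\frac{11}5$, we have $\|\nabla\bu\|_{11/5}^{11/5}\le cy$ and
$|\nabla\bu|^{6/5}\le c|\bS|$. By Sobolev's inequality and
interpolation,
\[
  \|(\bu\cdot\nabla)\bu\|_2^2\le\|\bu\|_{33/4}^2\|\nabla\bu\|_{66/25}^2
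  \le c\,\|\nabla\bu\|_{11/5}^{88/25}\|\nabla\bu\|_{36/5}^{12/25}
  \le c\,y^{8/5}\|\bS\|_6^{2/5}.
\]
Moreover $\|\bS\|_1\le cy$, so~\eqref{eq:H1} gives
$\|\bS\|_6\le c\,(\|\bw\|_2+\|(\bu\cdot\nabla)\bu\|_2+y)$. By Young's
inequality,
\begin{equation}\label{eq:conv}
  \|(\bu\cdot\nabla)\bu\|_2^2\le\tfrac14\|\bw\|_2^2+cy^2,\qquad
  \|\bS\|_6\le c\,(\|\bw\|_2+y).
\end{equation}
Thus~\eqref{eq:testw} becomes $\frac14\|\bw\|_2^2+y'\le cy^2$. As $y$ is
bounded in $L^1(0,T)$, Gronwall's lemma proves~\eqref{eq:strong}.

\subsection{Regularity in time}
The computation in Lemma~\ref{lem:unique}, applied to difference
quotients of $\bu$ in time, shows that $\bw\in L^2_{\rm loc}(0,T;V_2)$.
Since $\nabla\bu$ is bounded for $t\le T'<T$, we may differentiate the
equation. We obtain $\partial_t\bw\in L^2_{\rm loc}(0,T;V_2^*)$, hence
$\bw\in C((0,T);L^2_{\diver})$, and for $\bv\in V_2$
\begin{equation}\label{eq:w}
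  \begin{gathered}
    \langle\partial_t\bw,\bv\rangle+\int_\Omega\partial_t\bS\cdot\nabla\bv\,dx
    =\ell_t(\bv),\\
    \ell_t(\bv):=\int_\Omega\partial_t\bff\cdot\bv
    +(\bu\otimes\bw+\bw\otimes\bu)\cdot\nabla\bv\,dx .
  \end{gathered}
\end{equation}
Let
$\cQ(t):=\int_\Omega\partial_t\bS\cdot\nabla\bw\,dx\ge\kappa_0\|\nabla\bw(t)\|_2^2$.
Integration by parts gives
$|\ell_t(\bw)|\le c\|\bw\|_2+\|\nabla\bu\|_2\|\bw\|_4^2$. So the choice
$\bv=\bw$ and~\eqref{eq:strong} lead to
\[
  \tfrac d{dt}\|\bw\|_2^2+\cQ\le c\,(1+\|\bw\|_2^2).
\]
By~\eqref{eq:strong} there is a time in $(0,t_0/2)$ at which
$\|\bw\|_2^2\le c/t_0$. Consequently
\begin{equation}\label{eq:wL2}
  \sup_{t_0/2<t<T}\|\bw(t)\|_2^2+\int_{t_0/2}^T\cQ\,dt\le c .
\end{equation}
Now~\eqref{eq:conv} bounds $\|\bS\|_6$. Hence, for almost all
$t\in(t_0/2,T)$,
\begin{equation}\label{eq:lower}
  \|\nabla\bu(t)\|_{36/5}+\|\bu(t)\|_\infty\le c,\qquad
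  |\ell_t(\bv)|\le c\,\|\nabla\bv\|_2 .
\end{equation}

\begin{lemma}\label{lem:time}
  We have $\|\bw(t)\|_{16/5}\le c$ for all $t\in[t_0,T)$.
\end{lemma}

\begin{proof}
  Fix $t$. For $0<\rho\le t_0/2$ put
  \[
    J(\rho):=\int_{t-\rho}^t\cQ(r)\,dr,\qquad
    I(\rho):=\int_0^\rho J(r)\,dr .
  \]
  For almost every $s\in(t-\rho,t)$ we have $\bw(s)\in V_2$. We use
  $\bv=\bw(r)-\bw(s)$ in~\eqref{eq:w} at time $r$ and integrate over
  $r\in(s,t)$. This gives
  \begin{align*}
    \tfrac12\|\bw(t)-\bw(s)\|_2^2+J(t-s)
    &=\int_\Omega(\bS(t)-\bS(s))\cdot\nabla\bw(s)\,dx\\
    &\quad+\int_s^t\ell_r(\bw(r)-\bw(s))\,dr .
  \end{align*}
  Next we integrate over $s\in(t-\rho,t)$. We apply
  Lemma~\ref{lem:path} to $s\mapsto\nabla\bu(s,x)$ for almost every
  $x$. It shows that the first term on the right contributes at most
  $\frac{119}{192}\rho J(\rho)$. By~\eqref{eq:lower}, the second
  contributes at most
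  \[
    c\,\rho\int_{t-\rho}^t\|\nabla\bw\|_2\,dr
    \le c\,\rho^{3/2}J(\rho)^{1/2}\le\tfrac1{192}\rho J(\rho)+c\,\rho^2 .
  \]
  Since $I'=J$, we arrive at
  \begin{equation}\label{eq:ode}
    \frac12\int_{t-\rho}^t\|\bw(t)-\bw(s)\|_2^2\,ds+I(\rho)
    \le\frac58\,\rho I'(\rho)+c\,\rho^2 .
  \end{equation}
  In particular $(\rho^{-8/5}I)'\ge-c\rho^{-3/5}$. We integrate from
  $\rho$ to $t_0/2$ and use~\eqref{eq:wL2} to get
  $I(\rho)\le c\rho^{8/5}$. As $J$ is nondecreasing,
  $J(\rho)\le I(2\rho)/\rho\le c\rho^{3/5}$ for $\rho\le t_0/4$.

  Let $\bw_\rho$ be the mean value of $\bw$ over $(t-\rho,t)$. For
  $\rho\le t_0/4$, \eqref{eq:ode} and Sobolev's inequality give
  \[
    \|\bw(t)-\bw_\rho\|_2^2\le c\,\rho^{3/5},\qquad
    \|\bw_\rho\|_6^2\le c\,J(\rho)/\rho\le c\,\rho^{-2/5}.
  \]
  By Chebyshev's inequality the set $\{|\bw(t)|>k\}$ has measure at
  most $c\,(\rho^{3/5}k^{-2}+\rho^{-6/5}k^{-6})$. For large $k$ we
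  choose $\rho=k^{-20/9}$ and obtain the bound $c\,k^{-10/3}$. This
  proves the lemma, because $\frac{16}5<\frac{10}3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
  It remains to prove~\eqref{eq:final}. By Lemma~\ref{lem:time}
  and~\eqref{eq:lower}, the field $\bg$ in~\eqref{eq:rhs} is bounded in
  $L^{16/5}(\Omega)$ for almost all $t\in(t_0,T)$.
  By~\eqref{eq:holder}, $\bS(t)$ is bounded in
  $C^{0,\lambda}(\overline\Omega)$. By~\eqref{eq:monotone} so is
  $\nabla\bu(t)$, and by continuity this holds for all $t\in[t_0,T)$.
  Moreover, $\|\bu(t)-\bu(s)\|_2\le c|t-s|$ by~\eqref{eq:wL2}. The
  interpolation inequality
  \[
    \|\nabla\bv\|_\infty\le c\,\|\bv\|_{C^{1,\lambda}}^{1-\beta}\|\bv\|_2^\beta,
    \qquad\beta:=\frac{2\lambda}{5+2\lambda},
  \]
  applied to $\bv=\bu(t)-\bu(s)$, gives~\eqref{eq:final}.
\end{proof}

\subsection{Global regularity}

\begin{proof}[Proof of Theorem~\ref{thm:unsteady}]
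  \emph{Step 1: Smooth $\cS$ and $\bu_0\in Y_m$.} Consider the solution
  from Lemma~\ref{lem:local}. If $T^*$ were finite, then
  \eqref{eq:final} with $T=T^*$ would make its gradient uniformly
  continuous on $[0,T^*)\times\overline\Omega$. Hence $T^*=\infty$. By
  Lemma~\ref{lem:unique} this solution is the only weak solution.

  \emph{Step 2: General $\cS$ and $\bu_0\in V_p$.} Note that
  $\int_0^1\ve(s)\frac{ds}s=\log\frac{\mu(1)}{\mu(0)}$ is finite. By
  cutting off near $0$ and mollifying locally, we find smooth functions
  $\ve_j\colon[0,\infty)\to[0,\frac13]$ which vanish near $0$ and
  satisfy
  \[
    \sup|\ve_j-\ve|+\int_0^\infty|\ve_j-\ve|\,\frac{ds}s\to0 .
  \]
  Put $\mu_j(s):=\mu(0)\exp\int_0^s\ve_j(r)\frac{dr}r$. These functions
  are admissible, and $\mu_j/\mu\to1$ uniformly. So they have
  $p$-growth with constants independent of $j$. The associated maps
  $\cS_j$ are smooth and converge to $\cS$ in $C^1$ on bounded sets.
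  Choose solenoidal $\bu_0^j\in C_0^\infty(\Omega)$ with
  $\bu_0^j\to\bu_0$ in $V_p$. Let $\bu^j$ be the global solutions given
  by Step~1.

  The bounds~\eqref{eq:strong} and~\eqref{eq:final} hold uniformly in
  $j$, for all $0<t_0<T<\infty$. Hence a subsequence converges to a
  field $\overline\bu$, weakly in the spaces of~\eqref{eq:strong}, and
  the gradients converge uniformly on each set
  $[t_0,T]\times\overline\Omega$. Therefore $\overline\bu$ is a weak
  solution of~\eqref{eq:main} which satisfies~\eqref{eq:strong}
  and~\eqref{eq:final}. By Lemma~\ref{lem:unique},
  $\bu=\overline\bu$. This proves~(iii).

  Let $\chi$ be a smooth function of $t$ with $\chi(t_0/2)=0$ and
  $\chi=1$ on $[t_0,T]$. On $[t_0/2,T]$ the field $\chi\bu^j$ solves
  the linear problem of Proposition~\ref{prop:BP} with zero initial
  value. The right-hand sides are uniformly bounded, and the
  coefficients $D\cS_j(\nabla\bu^j)$ converge uniformly to
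  $D\cS(\nabla\bu)$. So $\partial_t\bu^j$, $\nabla^2\bu^j$ and the
  pressure gradients are bounded in $L^m((t_0,T)\times\Omega)$ for
  every $m>5$. This proves~(i) for $\bu_0\in V_p$.

  \emph{Step 3: $\bu_0\in L^2_{\diver}$.} We have $\bu(t_1)\in V_p$ for
  almost every $t_1>0$. Step~2, with $t_1$ as the initial time,
  gives~(i). In particular $\bu(t_1)\in Y_m$ for all $t_1>0$ and
  $m>5$. If $\cS$ is smooth, Step~1 with initial time $t_1$ shows that
  $\bu$ and $\pi$ are smooth on $(t_1,\infty)\times\overline\Omega$.
  This is the first assertion of~(ii). The second was proved in Step~1.
\end{proof}

\end{document}
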